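\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Wmin}{W^{\mathrm{min}}}
\newcommand{\Wemb}{W^{\mathrm{emb}}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Rigidity of embedded minimal surfaces]{Rigidity of embedded minimal surfaces with prescribed growths and horizontal flux}
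\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study deformations of complete embedded minimal surfaces of finite total curvature in $\R^3$, with arbitrary genus and number of ends. We show that a deformation fixing the logarithmic growths of the ends and the horizontal flux is a translation. The L\'opez--Ros theorem is contained in the case of zero horizontal flux. If the conformal type is sufficiently general and no end is planar, the growths alone determine the surface locally, and the moduli space has at most the expected dimension there. Whether the growths always suffice remains open. The proofs use the Ax--Schanuel theorem and make no non-degeneracy assumption on the Jacobi operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers $g\geq 0$ and $r\geq 2$. Let $\cM(g,r)$ be the space of connected, complete, embedded minimal surfaces $M\subset\R^3$ of finite total curvature, with genus $g$ and $r$ horizontal ends, taken up to translation. Such a surface is conformally a compact Riemann surface $C$ with $r$ points removed. Its ends are graphs
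\begin{equation}\label{ends}
x_3=a_j\log|x|+b_j+O(|x|^{-1}),\qquad x=(x_1,x_2).
\end{equation}
The $a_j$ are the \emph{logarithmic growths}. An end is \emph{planar} if $a_j=0$, and \emph{catenoidal} otherwise. The growths sum to zero, the highest and lowest ends are catenoidal, and consecutive ends have opposite normals. We refer to \cite{HK} for these facts. We give $\cM(g,r)$ the topology of convergence of the Weierstrass data, recalled in Section~\ref{sec:data}.

\begin{defi}
The \emph{flux} of $M$ is the class $\varphi=(\varphi_1,\varphi_2,\varphi_3)\in H^1(M,\R)^3$ sending a loop to the integral of its unit conormal. The \emph{horizontal flux} is $(\varphi_1,\varphi_2)$.
\end{defi}

The flux around the $j$-th end is $(0,0,\pm2\pi a_j)$. The horizontal flux therefore vanishes in genus zero, and the following theorem classifies that case.

\begin{thm}[L\'opez--Ros \cite{LR}, P\'erez--Ros \cite{PR93}]\label{thm:LR}
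A surface in $\cM(g,r)$ with zero horizontal flux is a catenoid.
\end{thm}

There are also classifications for $r=2$ \cite{Schoen} and for $(g,r)=(1,3)$ \cite{Costa}. In higher genus there are many examples, some without any symmetry \cite{Tr02}.

\subsection{The dimension of the moduli space}

P\'erez and Ros \cite{PR96} showed that $\cM(g,r)$ is a manifold of dimension $r$ near every \emph{non-degenerate} surface, that is, one whose bounded Jacobi fields all come from rigid motions. Rotations about the vertical axis account for one dimension. The remaining $r-1$ match the number of independent growths, which leads to the following question.

\begin{question}\label{q:growth}
Does a continuous family in $\cM(g,r)$ with constant growths consist of congruent surfaces?
\end{question}

A positive answer would give $\dim\cM(g,r)\leq r$, including at degenerate surfaces. Our main result is that the answer is positive, for every $g$ and $r$, once the horizontal flux is also prescribed.

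\begin{thm}\label{main0}
A continuous path in $\cM(g,r)$ along which the growths and the horizontal flux are constant is a constant path.
\end{thm}

Applied to the rotated copies of a surface with zero horizontal flux, this recovers Theorem~\ref{thm:LR}. For non-zero horizontal flux we know of no earlier result of this kind valid for all $g$ and $r$.

The hypothesis on the flux can be dropped when the conformal type is general enough. Say that $C$ is \emph{$r$-general} if it has no non-constant meromorphic function of degree at most $r$, and the Hodge group of $J\times\overline J$ is $\Sp_{2g}\times\Sp_{2g}$. Here $J$ is the Jacobian of $C$ and $\overline J$ is its complex conjugate.

\begin{thm}\label{generic0}
Let $M\in\cM(g,r)$ have catenoidal ends and $r$-general compactification. Then every surface close to $M$ with the same growths is a rotation of $M$. Moreover $\cM(g,r)$ has dimension at most $r$ at $M$.
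\end{thm}

\subsection{Remarks and questions}

We fall short of a full answer to Question~\ref{q:growth}. Theorem~\ref{main0} applies to every surface, but prescribes more than the growths. Theorem~\ref{generic0} excludes all surfaces with a non-trivial symmetry, and we have not verified its hypothesis for any known example. It should be read as a constraint on a possible counterexample. One obstacle is that the Jacobians in a family may have a constant factor. The corresponding horizontal periods are then algebraic functions of the parameters, and functional transcendence says nothing about them.

By Theorem~\ref{main0}, Question~\ref{q:growth} is equivalent to the following.

\begin{question}
In a continuous family with constant growths, is the horizontal flux constant up to rotation?
\end{question}

Several ideas below come from earlier work. The persistence of embeddedness along a deformation is the mechanism of \cite{LR}. Proving rigidity by showing that a complex analytic fibre of a period map is compact is a method of Meeks, P\'erez and Ros \cite{MPR}. Lemma~\ref{isotropy} is a version, for punctured surfaces, of the isotropy of the period map of minimal surfaces in tori; see \cite{Ejiri}, and compare \cite{PR96}. Our analysis of degenerations rests on the work of Ros \cite{Ros}.

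The difficulty in arbitrary genus is monodromy. A flux that is constant for a fixed marking need not be bounded on the geometrically simple loops of the varying surface. We obtain such a bound from the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

\section{Some consequences of Ax--Schanuel}

From now on $(g,r)\neq(0,2)$, since in that case the surface is a catenoid and is determined by its growths. We fix a non-zero vector of growths $(a_1,\dots,a_r)$.

\subsection{Minimal surfaces as period conditions}\label{sec:data}

Let $W$ be the complex quasi-projective variety parametrizing the following data:
\begin{itemize}
\item a smooth projective curve $C$ of genus $g$ with a level $3$ structure, and distinct points $e_1,\dots,e_r$, with sum $E$;
\item sections $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ of $K_C(2E)$ without common zero, such that $\sum\Phi_i^2=0$, the forms $\Phi_1,\Phi_2$ have no residues, and $\Phi_3$ has at most a simple pole at $e_j$, with residue $-a_j$.
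\end{itemize}
It carries a universal curve. Put
\[
\alpha=-(\Phi_1+i\Phi_2),\qquad \beta=\Phi_1-i\Phi_2,\qquad dh=\Phi_3,\qquad G=\frac{\alpha}{dh}=\frac{dh}{\beta}.
\]
Since $\alpha\beta=dh^2$, at each $e_j$ one of $\alpha,\beta$ has a double pole and the other is holomorphic.

Let $\Wmin\subset W$ be the real analytic set where the class $[\Phi]\in H^1(C\setminus E,\C)^3$ is purely imaginary. At such a point $\re\int\Phi$ is a complete minimal immersion of $C\setminus E$, with Gauss map $G$ and ends as in \eqref{ends}. Its flux is given by $[\Phi]=i\varphi$. Let $\Wemb\subset\Wmin$ be the set where the immersion is an embedding. Every surface of $\cM(g,r)$ with the given growths comes from a finite, non-empty set of points of $\Wemb$.

For a path $c$ on the surface, let $\delta(c)$ be the increment of $x_1+ix_2$, and let $F(c)=\im\int_c\Phi_1+i\im\int_c\Phi_2$ be the horizontal flux. Then
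\begin{equation}\label{fluxformula}
\delta(c)=\frac12\Big(\overline{\textstyle\int_c\beta}-{\textstyle\int_c\alpha}\Big),\qquad
F(c)=i\Big(\delta(c)+{\textstyle\int_c\alpha}\Big)=i\Big(\overline{\textstyle\int_c\beta}-\delta(c)\Big).
\end{equation}

\begin{lem}\label{clopen}
$\Wemb$ is open and closed in $\Wmin$.
\end{lem}

\begin{proof}
This is the argument of \cite{LR}. Two disjoint ends are at positive distance \cite{LaR}, so on an embedded surface $a_j=a_k$ with $j\ne k$ implies $b_j\neq b_k$. The expansions \eqref{ends} are locally uniform on $\Wmin$. The ends of nearby immersions are thus disjoint outside a fixed compact set, and openness follows.

A limit of embeddings has no transverse self-intersection. By the maximum principle it is a finite covering of a properly embedded, hence two-sided, surface. Over a large compact piece of that surface, the approximating embeddings are normal multigraphs, and their sheets are ordered. The covering is therefore trivial. It has degree one because $C\setminus E$ is connected.
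\end{proof}

Let $\nabla$ be the Gauss--Manin connection. As the residues are fixed, the derivatives of $[\Phi]$ lie in $H^1(C,\C)^3$. On this space put
\[
\omega(u,v)=\sum_{i=1}^3\langle u_i,v_i\rangle,\qquad \langle u_i,v_i\rangle=\int_Cu_i\wedge v_i .
\]

\begin{lem}\label{isotropy}
Let $T\to W$ be a holomorphic map from a complex manifold, and let $\xi,\xi'$ be tangent vectors at a point of $T$. Then $\omega(\nabla_\xi[\Phi],\nabla_{\xi'}[\Phi])=0$.
\end{lem}

\begin{proof}
Near each $e_j$ choose a coordinate $z$, depending holomorphically on the parameter, in which whichever of $\alpha,\beta$ has a pole equals $d(1/z)$. Choose a smooth local trivialization of the family of curves that preserves these coordinates. Let $\dot\Phi$ and $\Phi'$ be the derivatives of $\Phi$ in the two directions. The polar parts of $\Phi$ are constant, so these are smooth closed forms on all of $C$. They represent the two classes.

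Away from $E$, write locally $\Phi=f\theta$, where $\theta$ is a non-vanishing $(1,0)$-form and $f$ is a $\C^3$-valued function with $f\cdot f=0$. Then $f\cdot\dot f=f\cdot f'=0$. Since also $\theta\wedge\theta=0$, we get
\[
\sum_i\dot\Phi_i\wedge\Phi_i'=\sum_i(\dot f_i\theta+f_i\dot\theta)\wedge(f_i'\theta+f_i\theta')=0.\qedhere
\]
\end{proof}

\subsection{Results from Hodge theory and transcendence}\label{sec:hodge}

The mixed Hodge structure on $H^1(C\setminus E)$ has the bigrading
\[
H^1(C\setminus E,\C)=H^{1,0}(C)\oplus H^{0,1}(C)\oplus I^{1,1},\qquad I^{1,1}=F^1\cap\overline{F^1},
\]
where $F^1$ is the space of forms with at most simple poles on $E$. On $\Wmin$ we have $\varphi_1,\varphi_2\in H^1(C,\R)$ and $\varphi_3\in I^{1,1}$.

Let $Z$ be a smooth irreducible variety mapping to $W$, and let $\VV$ be the local system of the groups $H^1(C\setminus E,\Q)$. We also allow $Z$ to map to $W\times\overline W$, where $\overline W$ is the conjugate variety. In that case $\VV$ is the direct sum of the two local systems. After a finite \'etale cover, the Zariski closure $\G$ of the monodromy group is connected. Let $\fg$ be its Lie algebra. We use two standard consequences of the theorem of the fixed part \cite{Andre,SZ}.
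\begin{itemize}
\item[(H1)] The group $\G$ is normal in the generic Mumford--Tate group, and its radical is unipotent. In particular $\fg$ is a mixed Hodge substructure of $\operatorname{End}(\VV_z)$ for every $z\in Z$.
\item[(H2)] In a local flat trivialization, the Hodge filtration stays in one $\G(\C)$-orbit.
\end{itemize}
The monodromy preserves the weight filtration and the intersection form, and acts trivially on residues. Hence, at every point,
\begin{equation}\label{decomp}
\fg_\C=\fg^-\oplus\fg^{0,0}\oplus\overline{\fg^-},\qquad \fg^-=\fg^{-1,1}\oplus\fg^{-1,0}.
\end{equation}
The elements of $\fg^-$ have image in the part of type $(0,1)$. The real elements of $\fg^{0,0}$ kill $I^{1,1}$, and act on the weight one part by infinitesimal isometries of the Hodge metric.

An algebraic group is \emph{sparse} if no proper connected complex Lie subgroup is Zariski dense. Our $\G$ is sparse. Indeed, the Lie algebra of a Zariski dense subgroup contains $[\fg_\C,\fg_\C]$, and $\G/[\G,\G]$ is a vector group by (H1). We need the following case of \cite[Theorem A]{BCFN}.

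\begin{thm}[Ax--Schanuel]\label{AS}
Let $P\to Z$ be an algebraic principal $\G$-bundle with a flat connection whose Galois group is the sparse group $\G$. Let $V\subset P$ be an irreducible algebraic subvariety. Let $\mathcal Y$ be an irreducible analytic subvariety of the intersection of $V$ with a local horizontal leaf. If the projection of $\mathcal Y$ is Zariski dense in $Z$, then
\[
\dim V\geq\dim\mathcal Y+\dim\G .
\]
\end{thm}

\begin{lem}\label{tangent}
Let $\sigma$ be an algebraic section of the flat bundle attached to $\VV^3$, and let $Y\subset Z$ be a small holomorphic disc that is Zariski dense. Trivialize $\VV$ near $Y$, and suppose that $\ell(\sigma)$ is constant on $Y$ for some linear map $\ell$. Then, for $y\in Y$ outside a discrete set and every $X\in\fg_\C$, there is $\xi\in T_yZ$ with
\[
\ell(\nabla_\xi\sigma)=\ell(X\sigma(y)).
\]
\end{lem}

\begin{proof}
The connection has regular singularities. Its frame bundle therefore has an algebraic reduction $P$ to $\G$, with Galois group $\G$. Over a neighbourhood $N$ of $Y$ write $P=N\times\G(\C)$, with leaves $N\times\{\gamma\}$. Let $V$ be the Zariski closure of $Y\times\{1\}$. The function $(z,\gamma)\mapsto\ell(\gamma^{-1}\sigma(z))$ is algebraic on $P$, so it is constant on $V$.

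At a general point of $Y\times\{1\}$, every local component of $V\cap(N\times\{1\})$ contains the germ of $Y\times\{1\}$. By Theorem~\ref{AS} these components have dimension at most $\dim V-\dim\G$. The local projection $V\to\G(\C)$ is thus a submersion at some smooth point.

This means that the connection form maps the tangent space of $V$ onto $\fg_\C$. That condition is Zariski open on the smooth locus of $V$, so it holds at $(y,1)$ for $y$ outside a discrete set. At such a point, each $X$ occurs in a tangent vector $(\xi,X)$ to $V$. Differentiating $\ell(\gamma^{-1}\sigma(z))$ along this vector gives the result.
\end{proof}

\subsection{Real families}\label{sec:real}

Let $w(s)$ be a non-constant real analytic arc in $\Wmin$, with flux $\varphi(s)$, and put $\eta=d\varphi/ds\in H^1(C,\R)^3$. The arc $(w(s),\overline{w(s)})$ extends to a holomorphic curve in $W\times\overline W$. Let $Z$ be a finite \'etale cover of the smooth locus of its Zariski closure, chosen so that $\G$ is connected. A small disc $Y$ in this curve, centred at a general real point, lifts to $Z$ and is Zariski dense there.

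At the real points, the two summands of $\VV$ are the cohomology of the same topological surface. This identifies them over $Y$. Write $X=(X_1,X_2)$ for an element of $\fg_\C$.

\begin{lem}\label{real}
For $s$ in some interval, the following hold.
\begin{enumerate}
\item $\omega(\eta,(X_1-X_2)\varphi)=0$ for all $X\in\fg_\C$.
\item There is $X\in\fg_\C$ with $X_1\varphi_3=\eta_3^{0,1}$ and $X_2\varphi_3=\eta_3^{1,0}$, where types refer to $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma=(\sigma_1,\sigma_2)$ consist of the classes of the two triples of forms. At real points $\sigma=(i\varphi,-i\varphi)$, so $\sigma_1+\sigma_2=0$ on $Y$. By Lemma~\ref{tangent}, at a general real point and for each $X$, there is $\xi$ with
\[
i(X_1-X_2)\varphi=\nabla_\xi\sigma_1+\nabla_\xi\sigma_2 .
\]
The derivatives of $\sigma_1$ and $\sigma_2$ along the arc are $i\eta$ and $-i\eta$. Lemma~\ref{isotropy}, for $W$ and for $\overline W$, shows that both terms on the right are $\omega$-orthogonal to $\eta$. This proves (1).

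By (H2), the derivative of the Hodge filtration along the arc is induced by some $X\in\fg_\C$. We may take $X\in\fg^-$, since the other summands of \eqref{decomp} preserve the filtration. The third components of $\sigma_1$ and $\sigma_2$ lie in $F^1$. So $X$ sends them to the parts of type $(0,1)$ of their derivatives, on $C$ and on $\overline C$ respectively. As $H^{0,1}(\overline C)=H^{1,0}(C)$, this is (2).
\end{proof}

\section{Proofs}

Theorem~\ref{main0} follows from its local form, in which fluxes are compared by parallel transport.

\begin{thm}\label{main}
Every point of $\Wemb$ is isolated among the points of $\Wmin$ with the same horizontal flux.
\end{thm}

There are two main ingredients. The first bounds the monodromy of the flux.

\begin{prop}\label{bounded}
Let $Y\subset\Wmin$ be a holomorphic disc along which the flux $\varphi$ is constant. Let $\Gamma$ be the monodromy group of the smooth locus of its Zariski closure. Then $\Gamma\varphi$ is bounded and $\Gamma\varphi_3$ is finite.
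\end{prop}

\begin{proof}
Pass to a finite \'etale cover and apply Lemma~\ref{tangent}, with $\sigma=[\Phi]$ and $\ell$ the identity. At a general point of $Y$, the space $\fg_\C\varphi$ consists of derivatives of $[\Phi]$. It is therefore $\omega$-isotropic, by Lemma~\ref{isotropy}.

Let $X\in\fg^-$. Then $X\varphi\in H^{0,1}(C)^3$. Since $\varphi$ is real,
\[
\omega(X\varphi,\overline{X\varphi})=\omega(X\varphi,\overline X\varphi)=0 .
\]
The Riemann bilinear relations give $X\varphi=0$.

Thus $\varphi$ is killed by the real Lie algebra $\mathfrak n$ whose complexification is generated by $\fg^-$ and $\overline{\fg^-}$. By \eqref{decomp}, $\mathfrak n$ is an ideal and $\fg_\R=\fg^{0,0}_\R+\mathfrak n$. Consequently $\G(\R)^0\varphi=K\varphi$, where $K$ is the connected subgroup with Lie algebra $\fg^{0,0}_\R$. This group fixes $\varphi_3$ and preserves the Hodge norms of $\varphi_1$ and $\varphi_2$. A subgroup of finite index in $\Gamma$ lies in $\G(\R)^0$, and the claim follows.
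\end{proof}

The second ingredient turns this bound into compactness.

\begin{prop}\label{compact}
Let $S\to W$ be a finite morphism from a connected variety with a base point $z_0$. Let $\Lambda\subset H^1(C_{z_0}\setminus E_{z_0},\R)^3$ be a compact set, invariant under $\pi_1(S,z_0)$, whose third components form a finite set. Let $S_\Lambda$ be the set of points of $S$ over $\Wemb$ whose flux, transported to $z_0$, lies in $\Lambda$. Then $S_\Lambda$ is compact.
\end{prop}

Its proof uses the weak compactness theorem of Ros \cite{Ros}; see also \cite[Section 4]{PR02} and \cite{Tr04}.

\begin{thm}[Ros]\label{weak}
Every sequence in $\cM(g,r)$ has a subsequence $(M_n)$ with the following property. There are connected, non-flat, complete embedded minimal surfaces $N_1,\dots,N_k$, of finite total curvature and with horizontal ends, and homotheties $h_{i,n}$, such that:
\begin{enumerate}
\item $h_{i,n}(M_n)$ converges smoothly on compact sets, with multiplicity one, to $N_i$;
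\item for every large $R$ and all $n$ large in terms of $R$, the balls $B_i=h_{i,n}^{-1}(B(0,R))$ are disjoint, and $M_n\setminus\bigcup B_i$ has $r$ components $\Omega_1,\dots,\Omega_r$;
\item each $\Omega_j$ contains one end, and is a graph over the complement of finitely many disjoint convex discs in the horizontal plane.
\end{enumerate}
\end{thm}

We also need to know on which loops the flux is controlled. Say that a loop on a surface $M$ has \emph{complexity at most $m$} if it is a concatenation of at most $m$ paths, each of one of two kinds:
\begin{itemize}
\item the nearest-point projection to $M$ of a segment, along which the nearest point is unique;
\item a lift to $M$ of a segment of the horizontal plane, along which $M$ is transverse to the vertical.
\end{itemize}

\begin{lem}\label{tame}
Fix $m$. On loops of complexity at most $m$ in the surfaces of $S_\Lambda$, the flux is bounded and its third component takes finitely many values.
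\end{lem}

\begin{proof}
The flat coordinates of a Gauss--Manin connection are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ on simply connected semialgebraic sets \cite{BM}. After stratifying the base, apply this to $H^1(C\setminus E)$ and to $H^1(C\setminus E,\{p,q\})$. It follows that $\Wmin$ is definable, and that $\re\int_q^p\Phi$ is a definable function over it. So the loops of complexity at most $m$, on all the embedded surfaces parametrized by $S$, form a definable family.

Partition the parameter set of this family into finitely many path connected pieces on which the loop varies continuously \cite[Chapters 3 and 6]{vdD}. On each piece the homology class of the loop is flat. Every loop of the family can thus be transported, along a path in $S$, to one of finitely many classes at $z_0$. Over $S_\Lambda$, its flux is the value of an element of $\Lambda$ on one of these classes.
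\end{proof}

\begin{proof}[Proof of Proposition~\ref{compact}]
The set $S_\Lambda$ is closed by Lemma~\ref{clopen}, and $S\to W$ is proper. It suffices to show that a sequence of surfaces $M_n$ from $S_\Lambda$ has a subsequence converging in $W$. Apply Theorem~\ref{weak} and fix a large $R$. We pass to further subsequences freely. All bounds are uniform in $n$.

\medskip\noindent\emph{Step 1: the scales are bounded above and below.}
The highest end of $N_i$ has non-zero vertical flux. By smooth convergence, a loop around it gives loops of bounded complexity on $M_n$. Their vertical fluxes are asymptotic to a non-zero constant times the radius of $B_i$. By Lemma~\ref{tame} they take finitely many values. We may therefore assume that each radius converges to a positive number. The distances between different balls tend to infinity, because (2) holds for every large $R$.

On each $\Omega_j$ we have $|G|\neq1$. For $R$ large, the normal along $\partial\Omega_j$ is almost vertical. The maximum principle gives $|G|\leq1/4$ or $|G|\geq4$ on all of $\Omega_j$. In particular $\Omega_j$ is the graph of a function $u_j$ with $|\nabla u_j|\leq1$. Going around the omitted discs, we get
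\begin{equation}\label{lip}
|u_j(x)-u_j(x')|\leq|x-x'|+O(1).
\end{equation}
Cover the horizontal projections of the balls by at most $k$ discs of bounded radius whose mutual distances tend to infinity. Let $D$ be the complement of these discs. Number the $\Omega_j$ so that $u_1<\dots<u_r$ on $D$.

\medskip\noindent\emph{Step 2: each ball meets consecutive graphs.}
Let $I_i$ be the set of $j$ such that $\Omega_j$ meets $\partial B_i$. The circles of $M_n\cap\partial B_i$ correspond to the ends of $N_i$. Their projections all surround the projection of the centre, so by (3) they belong to different $\Omega_j$. Hence $|I_i|\geq2$.

Choose $x_i\in D$ at bounded distance from the projection of $B_i$. If $j\in I_i$, then $(x_i,u_j(x_i))$ is at bounded distance from $B_i$, by \eqref{lip}. Conversely, suppose that this point is at bounded distance from $B_i$. By smooth convergence to $N_i$, it is joined to $\partial B_i$ by a path in $M_n$ outside the balls. So $j\in I_i$. Since the $u_j(x_i)$ are ordered, $I_i$ is an interval.

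\medskip\noindent\emph{Step 3: two of these intervals share at most one element.}
Suppose that $j,j+1\in I_i\cap I_{i'}$ with $i\neq i'$. The distance $d=|x_i-x_{i'}|$ tends to infinity. Otherwise \eqref{lip} would bound the distance between the two balls.

Join $x_i$ to $x_{i'}$ in $D$ by a polygon with boundedly many edges and length $d+O(1)$. Follow its lift to one of $\Omega_j,\Omega_{j+1}$ forwards, and its lift to the other backwards. By smooth convergence to $N_i$ and $N_{i'}$, we can close up these lifts with paths of bounded length and complexity. We obtain a loop $c$ of bounded complexity.

The two graphs have opposite normals. Take the forward lift on the one where $|G|\leq1/4$. There $|\alpha|\leq|\beta|/16$, whence $|\alpha|\leq\frac{2}{15}|d(x_1+ix_2)|$. On the other graph $\beta$ satisfies the same bound. By the two expressions for $F$ in \eqref{fluxformula}, the main terms of the two lifts are equal, and
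\[
|F(c)|\geq2d-\tfrac4{15}d-O(1).
\]
This contradicts Lemma~\ref{tame}.

\medskip\noindent\emph{Step 4: there is only one ball.}
Suppose that $k\geq2$. The incidence graph of the $\Omega_j$ and the balls is connected, and by Steps 2 and 3 it is a tree. Moreover some $j$ is the largest element of one interval, the smallest element of another, and belongs to no third one. Then $A=\Omega_j\cup\{e_j\}$ is an annulus, and each of its boundary circles separates $C$.

Say $|G|\leq1/4$ on $A$; otherwise exchange $\alpha$ and $\beta$. The form $\beta$ has no zero on $A$, and its only pole there is the double pole at $e_j$. So $\alpha=G^2\beta$ is holomorphic on $A$, and \emph{all its zeros there have even order}. Since $\alpha$ has no residues on $C$, its periods along separating circles vanish. Thus $\alpha=df$ on $A$.

The two boundary circles correspond to the highest end of one limit surface and the lowest end of another. These ends are catenoidal. At their punctures the limit of $\alpha=dh^2/\beta$ is therefore holomorphic and non-zero, and its primitive is a local coordinate. For $R$ and $n$ large, $f$ consequently embeds a neighbourhood of each boundary circle. It sends the side belonging to $A$ to the inside of the image Jordan curve.

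Use $f$ to glue to $A$ the exteriors, in the Riemann sphere, of these two Jordan curves. We get a compact Riemann surface of genus zero, on which $f$ is meromorphic with exactly two poles, both simple. By Riemann--Hurwitz, $f$ has two simple critical points. They lie in $A$, where they are simple zeros of $\alpha$. This is a contradiction.

\medskip\noindent\emph{Step 5: convergence.}
Now $k=1$. Up to translation, $M_n$ converges smoothly on compact sets to a surface of the same topological type, and each $\Omega_j\cup\{e_j\}$ is a disc. Suppose that $\beta$ is the form with a pole on this disc. Its primitive has one simple pole and embeds the boundary, so it is univalent by the argument principle. In the resulting coordinate $z=1/\int\beta$, suitably normalized, the holomorphic functions $\alpha/dz$ and $z\,dh/dz$ converge near the boundary. They converge on the whole disc by Cauchy's formula. Hence the pointed curves and their forms converge in $W$.
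\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first show that a point of $\Wemb$ is isolated in its fibre of the local period map $w\mapsto[\Phi]$ on $W$. This fibre is complex analytic and lies in $\Wmin$. If the point is not isolated, then by Lemma~\ref{clopen} the fibre contains a holomorphic disc $Y\subset\Wemb$.

Let $S$ be the normalization of the Zariski closure of $Y$. Since $S$ is normal, its monodromy group is the group $\Gamma$ of Proposition~\ref{bounded}. Let $\Lambda$ be the closure of $\Gamma\varphi$. By Propositions~\ref{bounded} and~\ref{compact}, $S_\Lambda$ is compact. Let $\mathcal K\subset S_\Lambda$ be the set of points that are not isolated in their fibre of the local period map on $S$. It is non-empty, and it is closed by semicontinuity of fibre dimension. By Lemma~\ref{clopen}, every point of $\mathcal K$ is the centre of a non-constant holomorphic disc contained in $\mathcal K$.

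On $C$ consider the function $\kappa=dG/(G\,dh)$. It is regular wherever $G\neq0,\infty$. For $\zeta\in\C^*$ write, counting multiplicities,
\[
\prod_{p\in G^{-1}(\zeta)}(T-\kappa(p))=\sum_m c_m(\zeta)T^m,
\qquad
\Psi=\sum_m\int_{|\zeta|=1}|c_m(\zeta)|^2\,|d\zeta| .
\]
The function $\Psi$ is continuous on $S$, and the $c_m$ depend holomorphically on the parameter. Take a disc in $\mathcal K$ centred at a point where $\Psi|_{\mathcal K}$ is maximal. By the maximum principle, every function $c_m$ is constant along this disc. So the local branches of $\kappa$, as functions of $G$, are constant along it.

These branches determine $\Phi$ in the coordinate $G$, because $dh=dG/(G\kappa)$. The surfaces of the disc thus share an open piece up to translation, and coincide by analytic continuation. A surface comes from only finitely many points of $S$, so the disc is constant. This contradiction proves the first claim.

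Now suppose that a point of $\Wemb$ is not isolated among the points of $\Wmin$ with the same horizontal flux. By curve selection, it lies on a non-constant real analytic arc with $\eta_1=\eta_2=0$. Insert the element $X$ of Lemma~\ref{real}(2) into Lemma~\ref{real}(1). We find
\[
0=\langle\eta_3,\eta_3^{0,1}-\eta_3^{1,0}\rangle=2\big\langle\eta_3^{1,0},\overline{\eta_3^{1,0}}\big\rangle .
\]
Thus $\eta_3=0$ on an interval, and on the whole arc by analyticity. The arc lies in a fibre of the period map, contrary to the first claim.
\end{proof}

\section{Constant growths and general conformal types}

We now remove the hypothesis on the flux when the monodromy is large. The following is the first assertion of Theorem~\ref{generic0}.

\begin{thm}\label{generic}
Let $w_0\in\Wemb$ have underlying curve $C$ and Jacobian $J$. Assume that:
\begin{itemize}
\item[A1.] the Hodge group of $J\times\overline J$ is $\Sp_{2g}\times\Sp_{2g}$;
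\item[A2.] $C$ has no non-constant meromorphic function of degree at most $r$;
\item[A3.] all the $a_j$ are non-zero.
\end{itemize}
Then, near $w_0$, the set $\Wemb$ is the orbit of $w_0$ under rotations about the vertical axis.
\end{thm}

\begin{proof}
Note that A2 forces $g\geq3$. By curve selection, it suffices to show that every non-constant real analytic arc $w(s)$ in $\Wemb$ through $w_0$ stays in this orbit. We use the notation of Section~\ref{sec:real}. The Hodge group can only decrease under specialization. So by A1, the generic Hodge group of the weight one part of $\VV$ over $Z$ is $\Sp_{2g}\times\Sp_{2g}$.

We claim that $\eta_3=0$. Let $\fu\subset\fg$ be the ideal acting trivially on the weight one part. It is a subspace of
\[
\big(L^\vee\otimes H^1(C,\Q)\big)\oplus\big(L^\vee\otimes H^1(\overline C,\Q)\big),
\]
where $L$ is the space of residues. By (H1) it is stable under $\Sp_{2g}\times\Sp_{2g}$. Hence
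\[
\fu=\fu_1\oplus\fu_2,\qquad \fu_1=L_1\otimes H^1(C,\Q),\quad \fu_2=L_2\otimes H^1(\overline C,\Q),
\]
for subspaces $L_1,L_2\subset L^\vee$. In particular $\fu_{1,\R}\varphi_3$ is either $H^1(C,\R)$ or zero.

In the first case Lemma~\ref{real}(1) gives $\eta_3=0$, since $\fu$ kills $\varphi_1$ and $\varphi_2$. In the second case $X_1\varphi_3=0$ for every $X\in\fg_\C$, since the summands $\fg^{p,-p}$ kill $I^{1,1}$ and the remaining ones make up $\fu_\C$. Then Lemma~\ref{real}(2) gives $\eta_3=0$. By analyticity the claim holds on the whole arc.

Suppose first that the isomorphism class of $C$ varies along the arc. By Torelli's theorem and (H2), $\G$ acts non-trivially on $H^1(C)$. Its image in $\Sp_{2g}\times\Sp_{2g}$ is connected and normal, so it contains the first factor. Lemma~\ref{real}(1) now reads
\[
\langle\eta_1,A\varphi_1\rangle+\langle\eta_2,A\varphi_2\rangle=0\qquad\text{for all }A\in\mathfrak{sp}_{2g}.
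\]
The forms $\langle\,\cdot\,,A\,\cdot\,\rangle$ are all the symmetric bilinear forms. So the tensor $\varphi_1\otimes\varphi_1+\varphi_2\otimes\varphi_2$ is constant. A continuous path of pairs with this property is obtained from its initial pair by a continuous path of rotations. After rotating the surfaces, their horizontal flux is constant, and Theorem~\ref{main} applies.

Suppose next that $C$ is constant. The derivative of $dh$ along the arc is a meromorphic form on $C$ with at most double poles on $E$. It is exact, since $\eta_3=0$. Its primitive has degree at most $r$, and is constant by A2. So $dh$ is constant, and by A3 so are the points $e_j$.

At a zero of $dh$ of order $m$ the function $G$ has order $\pm m$. At each $e_j$ it has order $\pm1$, and it has no other zeros or poles. By continuity its divisor is constant, so $G_s=\lambda(s)G_0$ with $\lambda(s)\in\C^*$. By \eqref{fluxformula}, the horizontal periods close up exactly when $[\alpha]=\overline{[\beta]}$. Either $|\lambda(s)|=1$, and the arc consists of rotations, or $[\alpha]=0$. In the latter case the horizontal flux vanishes along the arc, and Theorem~\ref{main} applies again.
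\end{proof}

\begin{cor}
Under the assumptions of Theorem~\ref{generic}, the space $\cM(g,r)$ has dimension at most $r$ at the corresponding surface $M$.
\end{cor}

\begin{proof}
Otherwise, by stratification, the space of Weierstrass data of embedded surfaces contains a connected real analytic manifold $T$ of dimension greater than $r$ with $M$ in its closure. The failure of A1, A2 or A3 defines a countable union of closed real analytic sets. None of them contains $M$, so none contains $T$. The three assumptions therefore hold on a dense subset of $T$.

Choose a point of this subset near which the growth map $T\to\{\sum a_j=0\}\simeq\R^{r-1}$ has constant rank. The fibre through it has dimension at least two. This contradicts Theorem~\ref{generic}, and completes the proof of Theorem~\ref{generic0}.
\end{proof}

\end{document}
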